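# A single mobility edge in one-dimensional incommensurate lattices without self-duality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mobility edges have been seen numerically in the $t_1$–$t_2$ extension of the Aubry-André model and in the Schrödinger equation of a bichromatic optical lattice. We prove that they exist and are unique, and we locate them. For the $t_1$–$t_2$ model with the golden-mean ratio, the proof covers every potential strength and all $0<t_2\le t_1/10$. At small $t_2$ the edge is given by a convergent series whose second-order term depends on the incommensuration. For the Schrödinger equation with the same ratio, the proof covers the transition of the lowest band at every primary depth of at least 12 recoil energies, with no tight-binding approximation. The localization length is expressed through the band structure of the primary lattice, with explicit error bounds. The mobility edge persists however deep the lattice is.

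---

Interference can confine a quantum particle in a random potential [1], and also in a potential made of two incommensurate periods. The standard description of the second case is the Aubry-André (AA) model [2], which has been realized with cold atoms [3]. Its self-duality forces all states to localize at the same potential strength. Biddle, Wang, Priour and Das Sarma [4] found numerically that the threshold becomes energy dependent when next-nearest-neighbor hopping is added, and when the continuum equation is solved for a shallow lattice. The resulting mobility edge has been seen in other computations [5] and in experiment [6].

Exact edges are known for specially constructed models [7,8], and several have been proved [9]. For the two models of Ref. [4], the available formulas are approximations, obtained from a nearby self-dual model [7] or from a matching ansatz [10]. Rigorous work in the continuum has given localization at low energy in strong potentials [11], extended states at high energy [12], and asymptotic transitions when one period is very long [13]. Avila's theory [14] classifies each energy, but it does not limit the number of transitions: perturbations of the critical AA model can have arbitrarily many. To our knowledge, a single sharp edge has not been established for either model.

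Here we establish it for both. In each case the inverse localization length on the spectrum is $\max\{0,\Phi(E)\}$, and the main step is to show that $\Phi$ changes sign only once. For the $t_1$–$t_2$ model this follows from a basis in which the transfer matrix has nonnegative entries. For the Schrödinger equation it follows from a convergent expansion of the Hill determinant.

We use units $k_L=E_r=1$, where $k_L$ is the primary wave vector and $E_r$ the recoil energy. After a shift of position and energy, the continuum Hamiltonian is

$$H=H_0+\frac{V_1}{2}\cos(2\alpha x+\theta),\qquad H_0=-\frac{d^2}{dx^2}+V_0\sin^2x, \tag{1}$$

with $\alpha>0$ irrational. The $t_1$–$t_2$ model, with $t_1=1$ and $t_2=\tau>0$, is

$$u_{n+1}+u_{n-1}+\tau(u_{n+2}+u_{n-2})+V_nu_n=Eu_n, \tag{2}$$

where $V_n=V\cos\theta_n$ and $\theta_n=\theta+2\pi\alpha n$. Reversing the sign of $\tau$ only reflects the energy axis.

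We write $\Sigma$ for the spectrum and $\langle\cdot\rangle$ for an average over a phase or over the Brillouin zone. *Localized* means pure point spectrum with exponentially decaying eigenfunctions, and *extended* means purely absolutely continuous spectrum. We call $\alpha$ Diophantine if $\mathrm{dist}(n\alpha,\mathbb Z)\ge C/(n\ln^\nu n)$ for some $C>0$, $\nu>1$ and all $n\ge2$. This holds for almost every $\alpha$, and for $(\sqrt5-1)/2$.

We need three known facts about real analytic $2\times2$ transfer matrices of determinant one. Let $L(E,y)$ be the Lyapunov exponent after the substitution $\theta\to\theta-iy$, and let $L(E)=L(E,0)$.

(F1) $L(E,y)$ is even, convex and piecewise linear in $y$, with integer slopes [14]. Its slope at $y=0^+$ is called the acceleration. If $L(E)>0$ and the acceleration is zero, then $E\notin\Sigma$ [14,15]. In any dimension, Lyapunov exponents are jointly continuous in the analytic matrix and in $\alpha$ at irrational $\alpha$ [16].

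(F2) Let $\alpha$ be Diophantine, and consider a nearest-neighbor Schrödinger equation with an even analytic potential. There is a full-measure set of $\theta$, depending only on $\alpha$, with the following property. At any energy with $L>0$ and acceleration one, every solution of at most linear growth decays exponentially. This is the energy-by-energy form in which the localization theorem of Ref. [17] is proved.

(F3) Let $\alpha$ be Diophantine, let the matrix be homotopic to a constant, and let $L(E,y)=0$ near $y=0$. Unless the rotation number lies in a null set depending only on $\alpha$, the matrix is conjugate to a constant rotation, so all solutions are bounded. This combines almost reducibility [18] with Eliasson's theorem [12].

We also use that the density of states is the $\theta$-average of the spectral measures. A set with no weight in the density of states therefore has no spectral weight for almost every $\theta$.

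We begin with Eq. (2). Its $4\times4$ transfer matrix has exponents $\pm\gamma_1,\pm\gamma_2$, with $\gamma_1\ge\gamma_2\ge0$, and $\gamma_2$ is the inverse localization length. Its Aubry dual is a nearest-neighbor chain with hopping $V/2$ and potential $2\cos k+2\tau\cos2k$. The dual has the same density of states, and we call its exponent $\hat L$.

Haro and Puig [19] proved that $\hat L+\ln(V/2)=\gamma_1+\gamma_2+\ln\tau$. Ge, Jitomirskaya, You and Zhou [20] proved that $\gamma_2\hat L=0$ on $\Sigma$. Hence, on $\Sigma$,

$$\gamma_2=\max\{0,\Phi\},\qquad \hat L=\max\{0,-\Phi\},\qquad \Phi\equiv\ln\frac{V}{2\tau}-\gamma_1. \tag{3}$$

An identity of this kind was used in Ref. [21] to relate the edges of dual models. It leaves the number of zeros of $\Phi$ undetermined.

**Theorem 1.** *Suppose that $\tau\le1/22$, or that $\tau\le1/10$ and $|\cos\pi\alpha|\le0.363$.*

*1) For every $V>0$ there is an energy $E_c$ such that, on $\Sigma$, $\Phi>0$ for $E<E_c$ and $\Phi<0$ for $E>E_c$.*

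*2) For a nonempty open set of $V$ there is spectrum on both sides of $E_c$.*

*3) For Diophantine $\alpha$ and almost every $\theta$, the spectrum is localized below $E_c$ and extended above it.*

*4) For bounded $E$, $V$ and small $\tau$, the curve $\Phi=0$ is given by a convergent series*

$$V_c(E)=2+2\tau E-2\tau^2\left(E^2+2\cos2\pi\alpha\right)+O(\tau^3). \tag{4}$$

The golden mean has $|\cos\pi\alpha|=0.3623\ldots$, so the theorem covers all the nonzero values of $t_2$ in Fig. 1 of Ref. [4]. As usual for quasiperiodic systems, $E_c$ may fall in a gap.

To prove 1), we split the fourth-order equation into two second-order equations with positive coupling, as in classical oscillation theory [22]. Replace $u_n$ by $(-1)^nu_n$, and set $(Tu)_n=u_{n+1}+u_{n-1}$ and $c=1/(2\tau)$. Then $\Phi=\ln(cV)-\gamma_1$, and Eq. (2) becomes

$$(T-c)^2u=(W-2cV_n)u,\qquad W=c^2+2+2cE. \tag{5}$$

Let $h_n$ be a continuous periodic function of $\theta_n$, to be chosen below. Put $c_n=c-h_n$ and $c_n'=c+h_{n+1}$. Substitution shows that Eq. (5) is equivalent to

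$$\begin{aligned}(Tu)_n&=c_nu_n+p_n,\\ (Tp)_n&=c_n'p_n+(W-\xi_n)u_n-(h_{n+1}-h_{n-1})u_{n-1},\end{aligned}$$

where $\xi_n=2cV_n-c(h_{n+1}-h_n)+h_nh_{n+1}$. For $\rho>0$, use the coordinates $(u_n-\rho u_{n-1},\ \rho u_{n-1},\ p_n-\rho p_{n-1},\ \rho p_{n-1})$. The transfer matrix is then

$$B_n=\begin{pmatrix}c_n-\rho&c_n-\rho-\rho^{-1}&1&1\\ \rho&\rho&0&0\\ W-\xi_n&W-\xi_n'&c_n'-\rho&c_n'-\rho-\rho^{-1}\\ 0&0&\rho&\rho\end{pmatrix}, \tag{6}$$

with $\xi_n'=\xi_n+(h_{n+1}-h_{n-1})/\rho$. We require $c-|h_n|\ge\rho+\rho^{-1}$, and we choose constants $\xi_\pm$ with $-\xi_-\le\xi_n,\xi_n'\le\xi_+$. Two properties follow.

First, $\gamma_1$ is strictly increasing in $W$ for $W\ge\xi_+$. All entries of $B_n$ are nonnegative there. For $W>\xi_+$, any two indices are joined by a four-step path of positive entries that uses one of the two entries containing $W$. Every entry of $B_{n+3}\cdots B_n$ is therefore positive and strictly increasing in $W$. By compactness in $\theta$, raising $W$ multiplies all these entries by at least a fixed factor greater than one, which raises $\gamma_1$.

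Second, suppose $|W-\xi_n|,|W-\xi_n'|\le K$. In the $\ell^1$ norm with weights $(\sqrt K,\sqrt K,1,1)$, the column sums give $\|B_n\|\le\max(c_n,c_n')+\sqrt K$. By concavity of the logarithm,

$$e^{\gamma_1}\le c+\langle\max(-h_n,h_{n+1})\rangle+\sqrt K. \tag{7}$$

Statement 1) follows from the first property if $W>\xi_+$ at every $E\ge\min\Sigma$ where $\Phi\le0$. Either of two conditions guarantees this:

(a) $W>\xi_+$ at $\min\Sigma$;

(b) $W\ge-\xi_-$ at $\min\Sigma$, and the right side of Eq. (7) with $K=\xi_++\xi_-$ is less than $cV$.

Take first $h_n=0$ and $\rho=1$, so that $\xi_\pm=2cV$. Equation (5) gives $W\ge(c-2)^2-2cV$ on $\Sigma$. Thus (a) holds if $\sqrt{cV}<c/2-1$, and (b) holds if $\sqrt{cV}>1+\sqrt{1+c}$. For $c\ge11$ these two ranges cover every $V$, which settles $\tau\le1/22$. For $c\ge5$ the second range contains all $V\ge2.4$.

It remains to treat $c\ge5$, $V\le2.4$ and $|\cos\pi\alpha|\le0.363$. We take

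$$h_n=\frac{V\sin(\theta_n-\pi\alpha)}{\sin\pi\alpha},\qquad \rho=1.8.$$

This is allowed because $|h_n|<2.58$. Since $h_{n+1}-h_n=2V_n$, the terms proportional to $c$ cancel from $\xi_n$. We obtain

$$-V^2\le\xi_n\le V^2\cot^2\pi\alpha,\qquad |h_{n+1}-h_{n-1}|\le4V|\cos\pi\alpha|,$$

$$\langle\max(-h_n,h_{n+1})\rangle=\frac{2V}{\pi}|\cot\pi\alpha|\le\frac V4.$$

We may therefore use $\xi_+=0.152V^2+0.81V$ and $\xi_-=V^2+0.81V$.

Because $(T+1)^2\ge0$, the operator in Eq. (2) is at least $(1-2\tau)T+V_n-3\tau$. Boca and Zaharescu [23] proved that $\|T+v\cos\theta_n\|\le\sqrt{4+v^2}$ whenever $\mathrm{dist}(\alpha,\mathbb Z)\ge1/4$, as is the case here. Hence, on $\Sigma$,

$$W\ge c^2-1-2\sqrt{4(c-1)^2+c^2V^2}\ge24-2\sqrt{64+25V^2},$$

where we used that the middle expression increases with $c$.

For $V\le1.55$ this gives $W>1.72$, while $\xi_+<1.63$, so (a) holds. For $1.55\le V\le2.4$ it gives $W\ge-V^2\ge-\xi_-$, and (b) follows from

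$$\frac5V+\frac14+\sqrt{1.152+\frac{1.62}{V}}<5.$$

The left side decreases with $V$ and is below $4.96$ at $V=1.55$. This proves 1).

For 2), note that $\Phi<0$ when $cV<1$. For large $V$, Eq. (7) with $h_n=0$ and $K=O(V)$ gives $\Phi>0$ on all of $\Sigma$. Let $V^*$ be the supremum of the $V$ for which $\Phi(\max\Sigma)<0$. Both $\Phi$ and the ends of $\Sigma$ are continuous in $V$. At $V^*$ we therefore have $\Phi(\max\Sigma)=0$, and so $\Phi(\min\Sigma)>0$ by 1). Hence there are $V$ just below $V^*$ with $\Phi(\min\Sigma)>0>\Phi(\max\Sigma)$, and this is an open condition.

For 3), Han and Schlag [24] proved localization for Eq. (2) on $\{\gamma_2>0\}$, for Diophantine $\alpha$ and almost every $\theta$. This covers $E<E_c$. Above $E_c$ we have $\gamma_2=0$, and $\gamma_1>0$ because $W>\xi_+$. By Ref. [20], the dual then has acceleration one, and $B_n$ is partially hyperbolic with a two-dimensional center. So the dual is localized there for almost every phase $k$, by (F2).

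A dual eigenfunction $\varphi$ yields the bounded solution $e^{ikn}\sum_m\varphi_me^{im\theta_n}$ of Eq. (2). For $k\notin\pi(\mathbb Z+\alpha\mathbb Z)$, this solution and its conjugate have disjoint frequencies, so they span the center. The center solutions are thus bounded for all $E>E_c$ outside a set with no weight in the density of states. The spectrum is purely absolutely continuous wherever they are bounded, by Theorem 1.1 of Ref. [25]. This proves 3).

For 4), set $y_n=-\tau u_{n+1}/u_n$ in Eq. (2), which gives

$$y_{n+1}=1+\frac{\tau(E-V_n)}{y_n}+\frac{\tau^2}{y_ny_{n-1}}-\frac{\tau^4}{y_ny_{n-1}y_{n-2}}.$$

For small complex $\tau$ this is a contraction on continuous functions $y(\theta)$ with $|y-1|\le1/2$. Its fixed point is analytic in $(\tau,E,V)$, and for real parameters it defines a Lyapunov exponent $\langle\ln y\rangle-\ln\tau$. This exponent is $\gamma_1$, because the Haro–Puig identity bounds $\gamma_1+\gamma_2$ by $-\ln\tau+O(1)$. The edge is therefore $\ln(V/2)=\langle\ln y\rangle$.

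Iteration gives $y_{n+1}=1+\tau(E-V_n)+\tau^2[1-(E-V_n)(E-V_{n-1})]+O(\tau^3)$, so

$$\langle\ln y\rangle=\tau E+\tau^2\left[1-\frac32E^2-\frac{V^2}{4}(1+2\cos2\pi\alpha)\right]+O(\tau^3).$$

The analytic implicit function theorem now yields Eq. (4). ∎

Equation (4) determines the accuracy of the earlier formulas. The line $V_c=2(1+\tau E)/(1+\tau^2)$ of Ref. [7] and the parabola $E_c=(V^2-2V)/(4\tau)-2\tau$ of Ref. [10] are both correct to first order. At second order the parabola is correct only in the limit $\cos2\pi\alpha\to-1$. No formula independent of $\alpha$ can be exact.

We turn to the Schrödinger operator (1). Let $\epsilon_j(k)$ be the bands of $H_0$. The lowest band fills an interval $[e_-,e_+]$ of width $w$ and is followed by a gap of width $\Gamma$. Let $v_k$ be the normalized periodic part of its Bloch function. Lyapunov exponents are measured per period $\pi$, and $L_0(E)$ is that of $H_0$, which vanishes in the bands. For $E<e_++\Gamma$ define

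$$\ln t(E)=\langle\ln|E-\epsilon_1(k)|\rangle-L_0(E),\qquad \ln g=\big\langle\ln|(v_{k+2\alpha},v_k)|\big\rangle,$$

$$\sigma(E)=\sum_{j\ge2}\left\langle\frac1{\epsilon_j(k)-E}\right\rangle>0. \tag{8}$$

Here $t(E)$ acts as an energy-dependent hopping, and $g$ as a form factor for the secondary lattice.

If $\Delta(E)$ is the trace of the one-period transfer matrix of $H_0$, then $L_0=\langle\ln|\Delta-2\cos\pi k|\rangle$. By Hadamard's theorem, $\Delta-2\cos\pi k$ is proportional to $\prod_j[1-E/\epsilon_j(k)]$. It follows that

$$\frac{d\ln t}{dE}=\sigma(E). \tag{9}$$

**Theorem 2.** *Suppose that*

$$w\le\frac{\Gamma}{100},\qquad \eta^2\equiv\frac{(2\alpha+\sqrt w)^2}{\Gamma+w}\le0.4, \tag{10}$$

*and put $\kappa=2\eta^2+10w/\Gamma\le0.9$. Let $0<V_1\le4w$, so that the spectrum descending from the lowest band lies in $I=[e_--2w,\,e_++2w]$.*

*1) On $\Sigma\cap I$,*

$$L(E)=\max\{0,\Phi\},\qquad \Phi=\ln\frac{gV_1}{4t(E)}+R(E,V_1), \tag{11}$$

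*where $R$ is real analytic and, throughout $I$,*

$$|\partial_ER|\le\kappa\sigma,\qquad |R|\le\left(6\eta^2+\frac{100w}{\Gamma}\right)w\sigma,\qquad |V_1\partial_{V_1}R|\le\frac{13w}{\Gamma}. \tag{12}$$

*2) The equation $\Phi=0$ defines an analytic, strictly increasing curve $V_1^c(E)<4w$ on $I$. For each $V_1$ there is thus at most one edge in $I$. For a nonempty open set of $V_1$, the set $\Sigma\cap I$ extends to both sides of it.*

*3) For Diophantine $\alpha$ and almost every $\theta$, the spectrum in $I$ is localized where $V_1>V_1^c(E)$ and extended where $V_1<V_1^c(E)$.*

*Condition (10) holds for all $V_0\ge12$ when $\alpha\le(\sqrt5-1)/2$, and for any fixed $\alpha$ when $V_0$ is large enough.*

As in Avila's treatment of the AA model [14], we compute $L(E,y)$ at a complex phase and then return to $y=0$ by convexity. Here $y$ cannot be sent to infinity, because the higher bands would be mixed in. We choose it so that the complexified potential is large compared with $w$ but smaller than $\Gamma$.

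Set $\lambda=V_1/4$ and $S=e^{2i\alpha x}$. The complexified secondary potential is

$$U=aS+bS^{-1},\qquad a=\lambda e^{y+i\theta},\quad b=\lambda e^{-y-i\theta}.$$

We first take $\alpha$ rational, with denominator $N$, and satisfying Eq. (10). A similar passage through periodic determinants is used in Ref. [24].

Work on $[0,N\pi]$ with boundary twist $e^{i\phi}$. Let $M_N$ and $M_N^0$ be the transfer matrices across this interval with and without $U$. Jensen's formula gives $NL(E,y)=\langle\ln|\mathrm{tr}M_N-2\cos\phi|\rangle_{\theta,\phi}$, and likewise for $L_0$. The Hill determinant identity [26] states that

$$\frac{\mathrm{tr}M_N-2\cos\phi}{\mathrm{tr}M_N^0-2\cos\phi}=\det\left[1+U(H_0-E)^{-1}\right]. \tag{13}$$

Let $P$ project on the $N$ states of the lowest band. Put $Q=1-P$, $D=Q(H_0-E)^{-1}$ and $G=PSP$. Factoring out $1+UD$ turns the right side of Eq. (13) into

$$\det(1+UD)\,\frac{\det_P[\epsilon_1-E+P(1+UD)^{-1}UP]}{\det_P(\epsilon_1-E)}.$$

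The matrix in the numerator equals $aG(1+X)$, where

$$X=(aG)^{-1}\Big[\epsilon_1-E+bG^\dagger+\sum_{j\ge1}(-1)^jP(UD)^jUP\Big].$$

The matrix $G$ is a weighted shift $k\to k+2\alpha$, so $\langle\ln|\det G|\rangle_\phi=N\ln g$. Provided $\|UD\|<1$ and $\|X\|<1$, we conclude that

$$L(E,y)=y+\ln\frac{g\lambda}{t(E)}+R,\qquad R=\frac1N\,\mathrm{Re}\,\big\langle\mathrm{tr}\ln(1+UD)+\mathrm{tr}\ln(1+X)\big\rangle_{\theta,\phi}. \tag{14}$$

We now bound each factor. Let $\psi$ be a normalized Bloch state of the lowest band, with mean momentum $\bar p$. The expectation of $H_0-e_-$ in $e^{i\beta x}\psi$ is $\epsilon_1-e_-+2\beta\bar p+\beta^2$. This is nonnegative for every real $\beta$, so $|\bar p|\le\sqrt w$. At $\beta=\pm2\alpha$ it is therefore at most $(2\alpha+\sqrt w)^2$, and it is at least $(\Gamma+w)\|QS^{\pm1}\psi\|^2$. Different quasimomenta remain orthogonal, so

$$\|QS^{\pm1}P\|,\ \|PS^{\pm1}Q\|\le\eta,\qquad \|G^{-1}\|\le1/g_0,\qquad g_0\equiv\sqrt{0.6}.$$

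Put $\Gamma'=\Gamma-2w$. For $E\in I$ we also have $\|\epsilon_1-E\|\le3w$, $0\le D\le1/\Gamma'$ and $\langle\mathrm{tr}D\rangle_\phi=N\sigma$. Define

$$A=\frac{|a|}{\Gamma'},\qquad \mu=\frac{\lambda}{\Gamma'}\le\frac1{98},\qquad d=\frac{3w}{\Gamma'}\le\frac3{98}.$$

Then $\|UD\|\le s$ and $\|X\|\le z$, term by term, where

$$s=A+\frac{\mu^2}{A},\qquad z=\frac1{g_0A}\left[d+\frac{\mu^2}{A}+\frac{\eta^2s^2}{1-s}\right].$$

At $A=0.4$ we have $s\le0.45$ and $z<0.736$, even if $\mu^2$ is raised to $0.02$. So Eq. (14) holds for $y$ near $y_0=\ln(0.4\Gamma'/\lambda)>0$.

Expand the logarithms in Eq. (14) into products of operators. The $\theta$-average keeps only products with equal powers of $a$ and $b$. Thus $R$ depends on $ab=\lambda^2$ and not on $y$.

Every surviving product contains a factor $D$, because the terms of $X$ without $D$ carry only negative powers of $e^{i\theta}$. We estimate one such factor in trace norm and all other factors in operator norm. An $E$-derivative replaces one $\epsilon_1-E$ by $-1$, or one $D$ by $D^2$. Writing $[\cdot]_0$ for the coefficient of $A^0$ in a Laurent series on $|A|=0.4$, we get

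$$|R|\le\sigma\Gamma'[\mathcal M]_0,\qquad |\lambda\partial_\lambda R|\le\sigma\Gamma'\mu\,\partial_\mu[\mathcal M]_0,\qquad |\partial_ER|\le\sigma[\mathcal N]_0, \tag{15}$$

$$\mathcal M=-\ln(1-s)-\ln(1-z),\qquad \mathcal N=\frac{s}{1-s}+\frac{1+\eta^2s^2/(1-s)^2}{g_0A(1-z)}.$$

Both constant terms are power series in $d$, $\eta^2$ and $\mu^2$ with nonnegative coefficients.

At $\mu=0$ they can be evaluated exactly. The function

$$f(A)=g_0A(1-z)=g_0A-d-\frac{\eta^2A^2}{1-A}$$

has one zero inside the circle $|A|=0.4$. Its other zero is

$$A_+=\frac{g_0+d+r}{2(g_0+\eta^2)},\qquad r=\sqrt{(g_0+d)^2-4d(g_0+\eta^2)}.$$

The residue at $A_+$ gives $\partial_d[\mathcal M]_0=[1/f]_0=(1-A_+)/(A_+r)$. The argument principle gives $[Af'/f]_0=1$, and $Af'=f+d-\eta^2A^2/(1-A)^2$. Together these yield

$$[\mathcal N]_0=(1+d)\,\frac{1-A_+}{A_+r}.$$

At $d=3/98$ and $\eta^2=0.4$ we have $r=0.7103\ldots$ and $A_+=0.6451\ldots$, so $[\mathcal N]_0<0.8$. Since $[\mathcal N]_0$ vanishes at $\eta=0$, positivity of the coefficients gives $[\mathcal N]_0\le2\eta^2$. Since $[\mathcal M]_0$ vanishes at $d=0$, it also gives $[\mathcal M]_0\le2\eta^2d$.

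The terms containing $\mu$ are at most $\mu^2/0.02$ times their sum at $\mu^2=0.02$. That sum is bounded by the value of the whole function at $A=0.4$, where $\mathcal M<1.95$ and $\mathcal N<17$. Hence

$$[\mathcal N]_0\le2\eta^2+850\mu^2\le\kappa,\qquad [\mathcal M]_0\le2\eta^2d+97.5\mu^2,\qquad \mu\,\partial_\mu[\mathcal M]_0\le195\mu^2.$$

The last bound uses $jx^j\le x$ for $0\le x\le1/2$ and $j\ge1$. With Eq. (15), these give the first two bounds in Eq. (12), and also $|\lambda\partial_\lambda R|\le200w^2\sigma/\Gamma$.

To bound $\sigma$, average $\ln t$ over the band with the arcsine distribution. The logarithmic potential of that distribution equals $\ln(w/4)$ on the band, so $t=w/4$ at some point of the band. Above the band, $t(E)\le E-e_-$. By Eq. (9), $\ln t$ is increasing and convex. Comparing its values at $e_++2w$ and near $e_++100w$ gives

$$w\sigma(E)\le\frac{\ln404}{98}<\frac1{16}\qquad(E\in I). \tag{16}$$

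This completes Eq. (12) for rational $\alpha$.

Now let rationals increase to the given irrational $\alpha$, which preserves Eq. (10). By (F1), $L(E,y)$ converges, and so does $R$. The series for $R$ extend holomorphically, with a uniform bound, to a fixed complex neighborhood of the range of $(E,\lambda^2)$. By Vitali's theorem the limit is analytic and obeys Eq. (12).

Thus $L(E,y)=y+\Phi$ near $y_0$. By (F1), only the slopes $0$ and $1$ can occur at smaller $y$, so

$$L(E,y)=\max\{L(E),\,y+\Phi\},\qquad 0\le y\le y_0. \tag{17}$$

In particular $L(E)\ge\Phi$. If $L(E)>\Phi$ the acceleration vanishes, and for $E\in\Sigma$ this forces $L(E)=0$. This proves 1).

For 2), Eqs. (9) and (12) give $\partial_E\Phi\le-(1-\kappa)\sigma<0$ and $\partial_{V_1}\Phi>0$. As $V_1\to0$, $\Phi\to-\infty$. At $V_1=4w$, Eq. (16) gives $\Phi\ge\ln(4g_0)-3/16-3.4/16>0$ on all of $I$. So $V_1^c(E)$ exists, is analytic and is strictly increasing. The continuity argument for Theorem 1, part 2), applied to the two ends of $\Sigma\cap I$, gives the open set of $V_1$.

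For 3), suppose first that $E\in\Sigma$ and $\Phi<0$. Then $L(E,y)=0$ near $y=0$ by Eq. (17), and (F3) applies. The rotation number is half the integrated density of states per period, which is continuous [15]. The exceptional energies in (F3) therefore have no weight in the density of states. At the remaining energies all solutions are bounded, which implies purely absolutely continuous spectrum [27].

If $\Phi>0$, then $L>0$ and the acceleration is one. To apply (F2), we reduce Eq. (1) exactly to a chain. Let $m_{ij}(\theta)$ be the transfer matrix of $(\psi,\psi')$ across $[0,\pi]$, and put $\omega=2\pi\alpha$. The lowest Dirichlet eigenvalue of $H_0$ on this interval is $e_++\Gamma$, as shown below. That of $H$ therefore lies above $I$, and so $m_{12}>0$.

The reflection $x\to\pi-x$ gives $m_{12}(\theta-\omega)=m_{12}(-\theta)$ and $m_{22}(\theta-\omega)=m_{11}(-\theta)$. Eliminating $\psi'$, we find for $\psi_n=\psi(n\pi)$

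$$\frac{\psi_{n+1}}{m_{12}(\theta_n)}+\frac{\psi_{n-1}}{m_{12}(\theta_{n-1})}=J(\theta_n)\psi_n,\qquad J(\theta)=\frac{m_{11}(\theta)}{m_{12}(\theta)}+\frac{m_{11}(-\theta)}{m_{12}(-\theta)}.$$

Solve $\chi(\theta)\chi(\theta+\omega)=m_{12}(\theta)$ by Fourier expansion of $\ln\chi$. The divisors $1+e^{ij\omega}$ are at worst polynomially small for Diophantine $\alpha$. There is thus a unique positive analytic solution, and it is even by uniqueness. With $\psi_n=\chi(\theta_n)u_n$,

$$u_{n+1}+u_{n-1}=\chi(\theta_n)^2J(\theta_n)\,u_n. \tag{18}$$

This chain has an even analytic potential, and it has the same exponent and acceleration as Eq. (1). The potential depends on $E$, but the set of phases in (F2) does not. So every generalized eigenfunction with $\Phi>0$ decays exponentially, and Shnol's theorem gives localization.

Finally we verify Eq. (10). Consider the ground states of $H_0$ on $[0,\pi/2]$ with Neumann (N) or Dirichlet (D) conditions at the two ends. The NN energy is $e_-$, and the ND and DN energies are the edges of the first gap. The DN state is also the Dirichlet ground state on $[0,\pi]$.

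Wronskians show that $\psi_{ND}/\psi_{NN}$ decreases in $x$ and that $\psi_{DN}/\psi_{NN}$ increases. The expectation of $\sin^2x$, which is the derivative of the energy with respect to $V_0$, is therefore smallest for ND and largest for DN. These two energies coincide at $V_0=0$, so they equal $e_+$ and $e_++\Gamma$ respectively. It also follows that $w$ decreases with $V_0$, while $\Gamma$ and $\Gamma+w$ increase.

It thus suffices to check $V_0=12$. There the three energies are $6+\zeta$, where $\zeta=-2.8344,\ -2.7854,\ 2.5190$ are Mathieu characteristic values. They can be checked by substitution in the standard continued fractions [28],

$$\zeta=-\cfrac{18}{4-\zeta-\cfrac{9}{16-\zeta-\cdots}},\qquad \zeta=1\mp3-\cfrac{9}{9-\zeta-\cfrac{9}{25-\zeta-\cdots}}.$$

So $w<0.05$ and $\Gamma+w>5.35$. This gives $w<\Gamma/100$, and $\eta^2<0.399$ for $\alpha\le(\sqrt5-1)/2$. As $V_0\to\infty$, $\Gamma\sim2\sqrt{V_0}$ and $w$ is exponentially small [28], so Eq. (10) eventually holds for any fixed $\alpha$. ∎

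For a cold-atom experiment, Theorem 2 gives the threshold from the primary band structure alone, with no fitted parameter:

$$V_1^c(E)=\frac{4t(E)}{g}\left[1+O(\kappa w\sigma)\right],\qquad \frac{d\ln V_1^c}{dE}=\sigma(E)\left[1+O(\kappa)\right]. \tag{19}$$

At fixed $\alpha$, $\kappa=O(V_0^{-1/2})$. The error is therefore a vanishing fraction of the variation of the threshold across the band. The intermediate phase, in which localized and extended states coexist [6], has a relative width in $V_1$ of order $w\sigma$ at most. This is why the transition computed at $V_0=30E_r$ in Ref. [4] looks like that of the AA model. The width is nevertheless nonzero at every depth satisfying Eq. (10), because each higher band contributes positively to $\sigma$.

In summary, we have proved that the $t_1$–$t_2$ model and the lowest band of the bichromatic lattice each have a single mobility edge in explicit parameter ranges, and we have located the edges in Eqs. (4) and (19). The statements about Lyapunov exponents hold for every irrational ratio in those ranges. The statements about spectral type require a Diophantine ratio and exclude a null set of phases. Our estimates do not reach the shallow lattice $V_0=2E_r$ studied in Ref. [4], or all potential strengths when $t_2>t_1/10$, and we make no claim about the number of edges there.

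**References**

[1] P. W. Anderson, Phys. Rev. **109**, 1492 (1958).

[2] S. Aubry and G. André, Ann. Israel Phys. Soc. **3**, 133 (1980).

[3] G. Roati *et al.*, Nature **453**, 895 (2008).

[4] J. Biddle, B. Wang, D. J. Priour, Jr., and S. Das Sarma, Phys. Rev. A **80**, 021603 (2009).

[5] D. J. Boers, B. Goedeke, D. Hinrichs, and M. Holthaus, Phys. Rev. A **75**, 063404 (2007); X. Li, X. Li, and S. Das Sarma, Phys. Rev. B **96**, 085119 (2017).

[6] H. P. Lüschen *et al.*, Phys. Rev. Lett. **120**, 160404 (2018).

[7] J. Biddle and S. Das Sarma, Phys. Rev. Lett. **104**, 070601 (2010); J. Biddle, D. J. Priour, B. Wang, and S. Das Sarma, Phys. Rev. B **83**, 075105 (2011).

[8] S. Ganeshan, J. H. Pixley, and S. Das Sarma, Phys. Rev. Lett. **114**, 146601 (2015).

[9] Y. Wang, X. Xia, J. You, Z. Zheng, and Q. Zhou, arXiv:2110.00962.

[10] D. Vu and S. Das Sarma, Phys. Rev. B **107**, 224206 (2023); W. Wang, X. Yang, and X. Tong, arXiv:2607.10996.

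[11] J. Fröhlich, T. Spencer, and P. Wittwer, Commun. Math. Phys. **132**, 5 (1990).

[12] L. H. Eliasson, Commun. Math. Phys. **146**, 447 (1992); for discrete time, S. Hadj Amor, *ibid.* **287**, 565 (2009).

[13] A. Fedotov and F. Klopp, Commun. Math. Phys. **227**, 1 (2002).

[14] A. Avila, Acta Math. **215**, 1 (2015).

[15] R. Johnson and J. Moser, Commun. Math. Phys. **84**, 403 (1982); R. Johnson, J. Differential Equations **61**, 54 (1986).

[16] A. Avila, S. Jitomirskaya, and C. Sadel, J. Eur. Math. Soc. **16**, 1915 (2014).

[17] R. Han and W. Schlag, arXiv:2212.05988.

[18] A. Avila, arXiv:2307.11071.

[19] A. Haro and J. Puig, *A Thouless formula and Aubry duality for long-range Schrödinger skew-products*, Nonlinearity **26**, 1163 (2013).

[20] L. Ge, S. Jitomirskaya, J. You, and Q. Zhou, arXiv:2306.16387.

[21] S. Lee, T. Cadez, and K.-M. Kim, arXiv:2601.15799.

[22] W. Leighton and Z. Nehari, Trans. Amer. Math. Soc. **89**, 325 (1958).

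[23] F. P. Boca and A. Zaharescu, arXiv:math-ph/0201028.

[24] R. Han and W. Schlag, arXiv:2306.15122.

[25] Z. Wang, D. Xu, and Q. Zhou, arXiv:2506.23098.

[26] R. Forman, Invent. Math. **88**, 447 (1987).

[27] B. Simon, Proc. Amer. Math. Soc. **124**, 3361 (1996).

[28] *NIST Digital Library of Mathematical Functions*, Chap. 28.
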